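\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[all]{xy}

\title{Cyclotomic descent and the height two telescope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\can}{can}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\TC}{\mathit{TC}}
\newcommand{\THH}{\mathit{THH}}
\newcommand{\TR}{\mathit{TR}}
\newcommand{\longto}{\longrightarrow}

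\begin{document}

\begin{abstract}
We identify the fiber of the map from the $T(2)$-local sphere to the
$K(2)$-local sphere in terms of the topological restriction homology of
the Adams summand, twisted by an Adams operation. For $p\ge7$ we use this
to calculate all the $v_2$-periodic homotopy groups of certain finite
complexes of type~$2$.
\end{abstract}

\maketitle

\section{Introduction}

This paper combines descent and trace methods in algebraic $K$-theory to
determine the part of $v_2$-periodic stable homotopy that complex bordism
does not detect. Fix a prime $p\ge5$, let $T(2)$ be the telescope of a
finite complex of type~$2$, and let
$$
F=\fib(L_{T(2)}\bS\to L_{K(2)}\bS)\,.
$$
Burklund, Hahn, Levy and Schlank \cite{BHLS23} disproved the telescope
conjecture by showing that $F\ne0$. Let $\ell$ be the $p$-complete
connective Adams summand, and let $\ell_\psi$ be the $\ell$-bimodule
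obtained by twisting with the Adams operation $\psi=\psi^{1+p}$.

\begin{theorem}[The telescopic fiber]\label{thmA}
For $p\ge5$ the unit map induces a Cartesian square
$$
\xymatrix{
L_{T(2)}\bS \ar[r]\ar[d] & L_{T(2)}\TR(\ell;\ell_\psi) \ar[d]\\
L_{K(2)}\bS \ar[r] & L_{K(2)}\TR(\ell;\ell_\psi) \,.
}
$$
\end{theorem}

The right hand column is accessible to calculation. The $T(2)$-local
sphere has a cyclotomic $\bZ_p$-extension \cite{CSY24}. Let $R_k$ be its
layer of degree~$p^k$, and let $V(1)=\bS/(p,v_1)$. The spectrum
$V(1)\wedge R_k$ is a compact object of the $T(2)$-local category.

\begin{theorem}[Periodic homotopy groups]\label{thmB}
Let $p\ge7$ and let $k$ be sufficiently large. The $\bF_p$-vector space
$\pi_n(V(1)\wedge R_k)$ has
\begin{itemize}
\item countably infinite dimension if $n$ is congruent modulo $2p^2-2$ to
one of $-1,0,1,\dots,2p-1$, or to one of $-2dp-1$, $-2dp$, $-2dp+1$ with
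$1\le d\le p-2$,
\item dimension one if $n\equiv-3$ or $n\equiv-4$ modulo $2p^2-2$,
\item dimension zero in all other cases.
\end{itemize}
\end{theorem}

Theorem~\ref{thmA} is proved in Section~\ref{sec:descent} and
Theorem~\ref{thmB} in Section~\ref{sec:calc}, where we also give an
explicit basis for $\pi_*(V(1)\wedge R_k\wedge F)$. The groups in
Theorem~\ref{thmB} yield all the $v_2$-periodic homotopy groups of a finite
complex of type~$2$ (Corollary~\ref{cor:finite}). We know of no earlier
calculation of this kind above height one. We do not make the bound on $k$
explicit, and we do not carry out the calculation for $k=0$.

The idea of probing $F$ with $\ell$ and its Adams operations, and of
simplifying calculations by passing to a high power of~$\psi$, comes from
\cite{BHLS23}, which builds on \cite{Lev22}, \cite{BMCSY25} and
\cite{AR02}. There one detects the failure of the telescope conjecture in
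a $K$-theory spectrum. Here we recover $F$ itself. The last section
explains what this says about the chromatic study of $K(\bS)$ proposed by
Dundas and Rognes \cite{DR18}.

\section{Twisted restriction homology}

\subsection{Conventions and quoted results}

Commutative ring means $E_\infty$ ring spectrum. The functors $\THH$,
$\TR$ and $\TC$ are implicitly $p$-completed. We write $L=L_{T(2)}$ and
$V=V(1)$. Colimits and smash products of $T(2)$-local spectra are formed
in the $T(2)$-local category. After smashing with a finite complex of
type~$2$ they agree with the ordinary ones. For a finite group $G$ the
norm $M_{hG}\to M^{hG}$ is an equivalence in this category \cite{Kuh04}.
Hence $(-)^{hG}$ preserves colimits there, and commutes with smashing by
spectra with trivial action.

Let $G_a=\bZ/p^a$. We write $\rho_a$ for its real regular representation
and $\chi_a$ for the character $1\mapsto e^{2\pi i/p^a}$. We view
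$G_a$-objects as $G_{a+1}$-objects by inflation, so that
$\chi_a=\chi_{a+1}^p$ and $\rho_a\subset\rho_{a+1}$.

Let $L\bS[\omega_{p^r}]$ be the height two cyclotomic extension of
\cite{CSY24}, and put $R_a=L\bS[\omega_{p^{a+1}}]^{h\bF_p^\times}$. This is a
faithful $G_a$-Galois extension of $L\bS$, where $1\in G_a$ acts as $1+p$.
Let $R_\infty=\colim_aR_a$. The corresponding extensions at height one are
$A_a=(L_{K(1)}\ell)^{hp^a\bZ}$, where $\bZ$ acts through~$\psi$. We put
$j_a=\tau_{\ge0}A_a$. The $\psi$-equivariant map $\colim_aj_a\to\ell$ is a
$p$-adic equivalence and an isomorphism on~$\pi_0$.

We use two theorems about algebraic $K$-theory.

\begin{theorem}[Purity \cite{LMMT24}, \cite{CMNN24}]\label{purity}
A map of $E_1$ rings that is a $T(1)$-equivalence and a $T(2)$-equivalence
induces an equivalence on $LK$.
\end{theorem}

\begin{theorem}[Cyclotomic redshift \cite{BMCSY25}]\label{redshift}
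There are $G_a$-equivariant commutative ring maps $R_a\to LK(A_a)$,
compatible as $a$ varies, such that
$R_a\wedge LK(B)\to LK(A_a\wedge_{A_0}B)$ is an equivalence for every
$K(1)$-local commutative ring~$B$.
\end{theorem}

In \cite{BMCSY25} this is proved for the extensions obtained by adjoining
$\omega_{p^r}$. The form above follows by taking $\bF_p^\times$-fixed points.

\subsection{Polygonic spectra}

Let $B$ be a connective $E_1$ ring and $M$ a connective bimodule. The
spectra $\THH(B;M^{\wedge_Bn})$, with their $C_n$-actions, form a polygonic
spectrum \cite{KMN23}. We usually keep only the terms with $n=p^i$. Thus a
polygonic spectrum $X$ is a sequence of spectra $X_i$ with $G_i$-action,
together with equivariant maps $\varphi\colon X_i\to X_{i+1}^{tC_p}$. Ours
will be uniformly bounded below, and
\begin{equation}\label{TRdef}
\TR(X)=\fib\Bigl(\varphi-\can\colon\prod_{i\ge0}X_i^{hG_i}\longto
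\prod_{i\ge1}X_i^{tG_i}\Bigr)\,.
\end{equation}
This functor is exact and lax symmetric monoidal. It is the limit of a
tower with layers $(X_i)_{hG_i}$, so it preserves connectivity. The
projections to the spectra $X_i^{hG_i}$ are the \emph{ghost components}. We
write $\TR(B;M)$ when $X$ comes from $(B,M)$.

If $M$ is $1$-connective, the relative $K$-theory
$\widetilde K(B\oplus\Sigma^{-1}M)$ of the split square-zero extension is the
reduced $K$-theory of $M$-twisted endomorphisms \cite{DM94}. By
\cite{LM12} the trace identifies it with the version of $\TR$ that uses all
$n\ge1$, and truncation at $n$ gives the $n$-th stage of its Taylor tower
in~$M$. After $p$-completion, $\TR(B;M)$ is therefore a natural retract of
$\widetilde K(B\oplus\Sigma^{-1}M)$.

Now let $B$ be commutative, with an automorphism $\sigma$. We write
$X(B,\sigma)$ for the polygonic commutative ring associated to the twisted
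bimodule $B_\sigma$. Its $i$-th term is $\THH(B;B_{\sigma^{p^i}})$. Put
$\TR(B,\sigma)=\TR(B;B_\sigma)$.

A genuine $G_a$-spectrum $Z$ determines a polygonic spectrum $\Phi Z$, whose
$i$-th term is the geometric fixed point spectrum for the subgroup
$p^iG_a$. Let
$$
\TR_a(B,\sigma)=\TR\bigl(X(B,\sigma)\wedge\Phi(DG_{a+})\bigr)
\simeq\TR(B^{G_a},\sigma')\,,
$$
where $B^{G_a}$ is the ring of functions on $G_a$ and
$(\sigma'f)(g)=\sigma f(g-1)$. This is a commutative ring on which $G_a$
acts by translation, and there are equivariant maps $\TR_a\to\TR_{a+1}$.
Restricting the action to $p^sG_a$ gives $\TR_{a-s}(B,\sigma^{p^s})$. The
terms of $\Phi(DG_{a+})$ vanish for $i<a$ and are coinduced from the trivial
subgroup of $G_a$ for $i\ge a$. Hence, with $X=X(B,\sigma)$,
\begin{equation}\label{TRa}
\TR_a(B,\sigma)^{hG_a}\simeq\fib\Bigl(\varphi-\can\colon
\prod_{i\ge a}X_i^{hG_i}\longto\prod_{i>a}X_i^{tG_i}\Bigr)\,.
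\end{equation}

\begin{lemma}\label{borel}
Suppose that $B$ is $T(2)$-acyclic, and let $X=X(B,\sigma)$.

(a) For each finite $G_a$-spectrum $Z$ the natural map
$L\TR(X\wedge\Phi Z)\to(Z\wedge L\TR_a(B,\sigma))^{hG_a}$ is an equivalence.

(b) For $d\ge1$ there is a natural equivalence
$$
L\TR(B;\Sigma^dB_\sigma)\simeq
\colim_a\,(S^{d\rho_a}\wedge L\TR_a(B,\sigma))^{hG_a}\,,
$$
where the transition maps use inflation and the inclusions
$\rho_a\subset\rho_{a+1}$.
\end{lemma}

\begin{proof}
(a) Precomposition with
$$
(Z\wedge\TR_a(B,\sigma))_{hG_a}\simeq\TR(X\wedge\Phi(EG_{a+}\wedge Z))
\longto\TR(X\wedge\Phi Z)
$$
gives the norm map. The cofiber of the displayed map is $\TR$ of a polygonic
spectrum that vanishes for $i\ge a$. It is thus a finite extension of
homotopy orbits of $T(2)$-acyclic spectra, and is $T(2)$-acyclic.

(b) The polygonic spectrum of $\Sigma^dB_\sigma$ has terms
$X_i\wedge S^{d\rho_i}$. It receives a map from $X\wedge\Phi S^{d\rho_a}$ that
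is an equivalence for $i\le a$ and is $dp^a$-connected for $i>a$. Pass to
the colimit over $a$ and apply~(a).
\end{proof}

\subsection{Square-zero extensions}

We need the following theorem of Kuhn \cite[\S2]{Kuh06}. There is a natural
map $\bigvee_{n\ge1}L(N^{\wedge n})_{h\Sigma_n}\to L\Sigma^\infty\Omega^\infty N$,
and there is an integer $c\ge1$ such that this map is an equivalence
whenever $N$ is $c$-connective, is $T(1)$-acyclic and has $p$-power torsion
homotopy groups.

\begin{lemma}\label{ghost}
Let $R$ be a connective $E_1$ ring, and let $M$ be a bimodule satisfying the
hypotheses of Kuhn's theorem. Then there is an equivalence
$$
L\widetilde K(R\oplus\Sigma^{-1}M)\simeq
\bigvee_{n\ge1}\bigl(L\THH(R;M^{\wedge_Rn})\bigr)^{hC_n}
$$
under which the ghost components give the canonical map from the sum to the
product.
\end{lemma}

\begin{proof}
For a finite connective spectrum $E$ put $N=M\wedge E$ and
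$\Theta(E)=L\widetilde K(R\oplus\Sigma^{-1}N)$. The spectrum
$K(R\oplus\Sigma^{-1}N)$ is obtained by Segal's construction from the space
of pairs $(P,f)$, with $P$ a finitely generated projective $R$-module and
$f\colon P\to N\wedge_RP$. Thus $\widetilde K(R\oplus\Sigma^{-1}N)$ is the
linearization of the $\Gamma$-spectrum
$$
r_+\longmapsto\colim_{(P_1,\dots,P_r)}\Sigma^\infty\Omega^\infty
\bigvee_{i=1}^r\Hom_R(P_i,N\wedge_RP_i)\,,
$$
where the colimit is over the space of $r$-tuples of such modules. All
structure maps are induced by maps of the $\Hom$-spectra, since they are
given by conjugation, projection and block sum. These spectra are retracts
of finite sums of copies of~$N$. Kuhn's theorem therefore splits $\Theta$
as a sum $\bigvee_m\Theta_m$, where $\Theta_m$ is $m$-homogeneous in~$E$.

Let $\Gamma_n(E)=(L\THH(R;N^{\wedge_Rn}))^{hC_n}$. Both $\Theta_m$ and
$\Gamma_n$ arise from multilinear functors by restricting to the diagonal
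and taking homotopy orbits or fixed points. The diagonal is both left and
right adjoint to the direct sum. So for $m\ne n$ the natural maps
$\Theta_m\to\Gamma_n$ are computed from a cross effect of order
$\max(m,n)$ of a functor of lower degree, and they are all null. On the
other hand, by \cite{LM12} and the vanishing of Tate constructions, the ghost
map $\Theta\to\prod_{m\le n}\Gamma_m$ is the $n$-excisive approximation. Hence
$\Theta_n\to\Gamma_n$ is an equivalence. Now take $E=\bS$.
\end{proof}

For $d\ge1$ let
$$
\Psi_d=\colim_a\,(LS^{d\rho_a})^{hG_a}\,.
$$
By Lemma~\ref{borel}(b), the unit maps $L\bS\to L\TR_a(j_0,id)$ induce a map
$\Psi_d\to L\TR(j_0;\Sigma^dj_0)$.

\begin{proposition}\label{colimit}
The map $\Psi_d\to L\TR(j_0;\Sigma^dj_0)$ is an equivalence. For each
$s\ge0$ it extends to an equivalence
$R_s\wedge\Psi_d\to L\TR(j_s;\Sigma^dj_s)$.
\end{proposition}

\begin{proof}
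The kernel of the finite localization $L_1^f$ on finite $p$-local spectra
is generated by~$V$. So for $B=\bS_{(p)}$ and for
$B=\bS_{(p)}\oplus\Sigma^{d-1}\bS_{(p)}$ there is a localization sequence
$\Perf(\End(V)\wedge B)\to\Perf(B)\to\Perf(L_1^fB)$. Put
$R=\tau_{\ge0}\End(V)$ and $M=\tau_{\ge c}\Sigma^d\End(V)$. By
Theorem~\ref{purity} we obtain a fiber sequence
\begin{equation}\label{locseq}
L\widetilde K(R\oplus\Sigma^{-1}M)\longto
L\widetilde K(\bS\oplus\Sigma^{d-1}\bS)\longto
L\widetilde K(j_0\oplus\Sigma^{d-1}j_0)\,.
\end{equation}
The first map is compatible with ghost components. The induced maps
$\THH(R;M^{\wedge_Rn})\to S^{dn}$ are $T(2)$-equivalences: taking connective
covers does not change the $T(2)$-localization of the cyclic bar
construction, and without the covers the source is the fiber of
$S^{dn}\to L_1^fS^{dn}$.

Now take $V$-homotopy groups. By Lemma~\ref{ghost} the first map in
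\eqref{locseq} is injective, so the second is surjective. The ghost map is
injective on the middle group, as we shall see in a moment, so the kernel of
the second map consists of the classes with only finitely many nonzero ghost
components. Passing to $p$-typical retracts, we find that
\begin{equation}\label{surj}
V_*L\TR(\bS;S^d)\longto V_*L\TR(j_0;\Sigma^dj_0)
\end{equation}
is surjective, with kernel described in the same way.

Consider the composites
$$
(S^{d\rho_a})_{hG_a}\longto(S^{d\rho_a}\wedge\TR_a(\bS,id))_{hG_a}
\longto\TR(\Phi S^{d\rho_a})\longto\TR(\bS;S^d)\,.
$$
They split the tower of $\TR(\bS;S^d)$, whose layers are increasingly
connected. This is the tom Dieck splitting. It identifies the source of
\eqref{surj} with $\bigoplus_aB_a$, where $B_a=V_*(LS^{d\rho_a})^{hG_a}$. The
ghost components of $z\in B_a$ are zero below level~$a$. At level $b\ge a$
they are given by the image of $z$ under the transition map $B_a\to B_b$.
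In particular the ghost map is triangular and injective, and the same
applies to the splitting of the middle term of \eqref{locseq}, indexed by
all $n\ge1$. The restriction of \eqref{surj} to $B_a$ is, by construction,
the composite $B_a\to V_*\Psi_d\to V_*L\TR(j_0;\Sigma^dj_0)$.

The kernel of \eqref{surj} is therefore the kernel of
$\bigoplus_aB_a\to\colim_aB_a=V_*\Psi_d$. This proves the first claim. The
second follows, as a retract, from Theorems~\ref{purity} and~\ref{redshift}
applied to $A_0\oplus\Sigma^{d-1}A_0$.
\end{proof}

\section{Cyclotomic descent}\label{sec:descent}

\subsection{Euler classes}

The next lemma converts information about the spheres $S^{\rho_a}$ into a
descent statement.

\begin{lemma}\label{euler}
Let $M_0\to M_1\to\cdots$ be a sequence of $T(2)$-local spectra, where $M_a$
has a $G_a$-action and the maps are equivariant. Suppose that
$$
\colim_{a\ge b}\,(S^{\rho_a}\wedge M_a)^{hp^bG_a}\simeq0
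$$
for every $b\ge0$. Then $\colim_aM_a^{hG_a}\to(\colim_aM_a)^{h\bZ}$ is an
equivalence.
\end{lemma}

\begin{proof}
The unit circle $S(\chi_a)$ is $\mathbb{R}/p^a\bZ$, so there are fiber
sequences
$$
(S^{-\chi_a}\wedge M_a)^{hG_a}\longto M_a^{hG_a}\longto M_a^{h\bZ}\,.
$$
They are compatible with the maps $x_{a,r}\colon S^{-\chi_a}\to S^{-\chi_r}$,
for $r\ge a$, that are dual to the power maps. We must show that the colimit
of the fibers is zero.

Choose a finite complex $Y$ of type~$2$ such that the mod~$p$ Adams
$E_2$-term of $\End(Y)$ vanishes above a line of slope $1/(2p^2-2)$, see
\cite[\S\S6.3--6.4]{Rav92}. For maps $f\colon\bS\to U$ and $g\colon\bS\to U'$
of $p$-local spectra with group action, write $f\mid g$ if $Y\wedge g$
factors equivariantly through $Y\wedge f$. This relation is transitive and is
preserved by smash products. Let $e_r\colon\bS\to S^{\chi_r}$ be the Euler
class. We claim that there is a constant $c_0\ge1$ such that
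\begin{enumerate}
\item $e_{r+1}^{\,m}\mid e_r^{\,n}$ whenever $m\le p^2n-c_0$, and
\item $e_r^{\,c_0}\mid x_{a,r}$ whenever $r-a$ is sufficiently large.
\end{enumerate}

Both statements can be checked for the circle group, with its standard
character $\chi$ in place of $\chi_{r+1}$ in (1) and of $\chi_r$ in (2). A
map factors through the Euler class of $m\chi$ if it is null on the sphere
$S(m\chi)$. In (1) the obstruction is thus a map to $\End(Y)$ from the Thom
spectrum of $-n\chi^p$ over $\bC P^{m-1}$. The source has dimension
$2m-2-2n$. The map factors through $n$ maps of Thom spectra that vanish in
mod~$p$ cohomology, because the Euler class of $\chi^p$ is divisible
by~$p$. So it has Adams filtration at least~$n$, and the vanishing line
gives~(1). In (2) the source has dimension $2c_0-2$, and the map factors
through $r-a$ maps of Thom spectra of fiberwise degree~$p$. It is null when
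$r-a$ is large.

Now let $z\in\pi_*(Y\wedge S^{-\chi_a}\wedge M_a)^{hG_a}$, and choose $b$ much
larger than~$a$. Smash the hypothesis with the $G_b$-spectrum
$Y\wedge S^{-\chi_a-\rho_b}$ and take $G_b$-homotopy fixed points. We find a
$b'\ge b$ such that the inflation of $z$ to $G_{b'}$ is killed by the Euler
class of $\rho_{b'}-\rho_b$. Characters of the same order have $p$-locally
equivalent spheres under $S^0$. So this Euler class can be identified with
$\tau_b$, where
$$
\tau_r=\prod_{r<q\le b'}e_q^{\,(p^q-p^{q-1})/2}\,.
$$
By (1), $e_{r+1}^{(p^2-1)n}\mid e_r^{\,n}$ for $n\ge c_0$. Descending
induction on $r\ge b$ now gives
$\tau_r\mid e_{r+1}^{2p^{r+1}}\mid e_r^{\,p^r}$, provided $p^b\ge c_0$. Since
$p^2-1\ge p^{3/2}$, repeated use of (1) also gives
$e_b^{\,p^b}\mid e_r^{\,c_0}$ for $r=\lfloor b/3\rfloor$. For $b$ large, (2) then
shows that $\tau_b\mid x_{a,r}$. Hence $x_{a,r}$ kills the inflation of~$z$,
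and $z$ vanishes in the colimit.
\end{proof}

\subsection{The unit map}

Let $\cT=L\TR(\ell,\psi)$. The map of pairs $(j_a,id)\to(j_a^{G_a},\psi')$
that sends $y$ to the function $g\mapsto\psi^gy$ is equivariant for the
Galois action on the source and the translation action on the target. We
obtain equivariant commutative ring maps
\begin{equation}\label{torsor}
R_a\longto LK(A_a)\simeq LK(j_a)\longto L\TR(j_a,id)\longto
L\TR_a(j_a,\psi)\longto L\TR_a(\ell,\psi)\,,
\end{equation}
compatible as $a$ varies. By Lemma~\ref{borel}(a) the $G_a$-homotopy fixed
points of the target are~$\cT$. Galois descent along $L\bS\to R_a$ therefore
gives equivariant equivalences
\begin{equation}\label{galois}
R_a\wedge\cT\simeq L\TR_a(\ell,\psi)\,.
\end{equation}

\begin{proposition}\label{unit}
The cofiber $C$ of $L\bS\to\cT$ satisfies
$C\simeq(R_\infty\wedge C)^{h\bZ}$.
\end{proposition}

\begin{proof}
Fix $s$. We first show that \eqref{torsor} induces an equivalence
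\begin{equation}\label{stage}
\colim_{a\ge s}\,(S^{\rho_a}\wedge R_s)^{hG_a}\longto
\colim_{a\ge s}\,(S^{\rho_a}\wedge L\TR_a(j_s,\psi))^{hG_a}
\simeq L\TR(j_s;\Sigma(j_s)_\psi)\,.
\end{equation}
Since $(-)^{hG_s}$ preserves colimits, we may replace $G_a$ by its subgroup
$p^sG_a\cong G_{a-s}$. This subgroup acts trivially on $R_s$, the
representation $\rho_a$ restricts to $p^s\rho_{a-s}$, and $\TR_a(j_s,\psi)$
restricts to $\TR_{a-s}(j_s,id)$. Under the last identification the map
$\TR(j_s,id)\to\TR_s(j_s,\psi)$ in \eqref{torsor} is the iterated Frobenius,
which agrees with the identity after precomposition with the trace. So we
are left with the map $R_s\wedge\Psi_d\to L\TR(j_s;\Sigma^dj_s)$ for $d=p^s$,
which is an equivalence by Proposition~\ref{colimit}.

The functor $(B,\sigma)\mapsto L\TR(B;\Sigma B_\sigma)$ preserves filtered
colimits, because the layers of its tower are increasingly connected, and
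it inverts $p$-adic equivalences. Take the colimit of \eqref{stage} over
$s$. By Lemma~\ref{borel}(b) and \eqref{galois} the result is that
$$
\colim_a\,(S^{\rho_a}\wedge R_a)^{hG_a}\longto
\colim_a\,(S^{\rho_a}\wedge R_a\wedge\cT)^{hG_a}
$$
is an equivalence. In other words,
$\colim_a(S^{\rho_a}\wedge R_a\wedge C)^{hG_a}\simeq0$. By Galois descent,
smashing with $R_b$ replaces $G_a$ by $p^bG_a$ in this formula. Hence
Lemma~\ref{euler} applies to $M_a=R_a\wedge C$, for which
$M_a^{hG_a}\simeq C$.
\end{proof}

\subsection{Comparison with the $K(2)$-local sphere}

It remains to identify $R_\infty^{h\bZ}$. The proof of the next lemma combines
the Thom isomorphism with the argument for Bousfield's key lemma
\cite[\S5]{Bou94}.

\begin{lemma}\label{sullivan}
Let $B$ be the $p$-completion of $B(C_{p^\infty}\rtimes\bF_p^\times)$. If $Z$ is
$T(2)$-local and $L(Z\wedge\Sigma^\infty B)\simeq0$, then $Z\simeq0$.
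\end{lemma}

\begin{proof}
The space $B$ is $(2p-3)$-connected, and $\Omega B$ is the $p$-completion of
$S^{2p-3}$ \cite{Sul74}. The path fibration is thus a $p$-adic spherical
fibration over $B$ whose Thom space is~$B$. Let $Q$ be the Bousfield
localization of $\bS$ at $V\wedge Z$. It is a $T(2)$-local commutative ring.
The fibration determines a map $f\colon B\to BSL_1Q=\Omega^\infty y$, where
$y$ is a spectrum. If $f$ is null, then the Thom isomorphism gives
$$
0\simeq V\wedge Z\wedge\Sigma^\infty B\simeq\Sigma^{2p-2}V\wedge Z\wedge B_+\,,
$$
and so $Z\simeq0$.

If $K$ is a connected space that is $V\wedge Z$-acyclic, then
$\Map_*(\Sigma K,BSL_1Q)\simeq\Map_*(K,\Omega^\infty Q)$ is contractible. This
applies to $K=B$. The spectrum $\tau_{\ge1}\bS\wedge B$ is built from copies
of $\Sigma^iB$ with $i\ge1$, so the adjoint $\Sigma^\infty B\to y$ of $f$
extends over $H\bZ\wedge B$. Hence $f$ factors through the classifying space
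of $K=\Omega^\infty\Sigma^{-1}(H\bZ\wedge B)$. This space $K$ is a product of
Eilenberg--Mac\,Lane spaces in degrees at least $2p-3\ge7$, so it is
$T(2)$-acyclic by \cite[Thm.~E]{CSY22}. The bar filtration of $BK$ has
quotients $\Sigma^iK^{\wedge i}$ with $i\ge1$. Therefore
$\Map_*(BK,BSL_1Q)$ is contractible, and $f$ is null.
\end{proof}

\begin{lemma}\label{Klocal}
The spectrum $R_\infty$ is $K(2)$-local, and
$R_\infty^{h\bZ}\simeq L_{K(2)}\bS$.
\end{lemma}

\begin{proof}
Let $F'=\fib(L_2^f\bS\to L_2\bS)$ and $Z=L(F'\wedge L\bS[\omega_{p^\infty}])$.
Hahn, Raksit and Wilson \cite[\S6.6]{HRW22} show that
$L_2^f\TC(\ell)\simeq L_2\TC(\ell)$, so $F'$ annihilates every
$\TC(\ell)$-module. Passing to the colimit in Proposition~\ref{colimit} gives
$R_\infty\wedge\Psi_d\simeq L\TR(\ell;\Sigma^d\ell)$, which is such a module.
Thus $Z\wedge\Psi_d\simeq0$ for all~$d$.

Lemma~\ref{euler}, with $M_a=Z$ and trivial actions, now shows that
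$\colim_aZ^{BG_a}\simeq Z^{B\bZ}\simeq Z^{B\bZ_p}$. The group $\bF_p^\times$ acts
on $\bZ_p$ and on each $G_a$ by multiplication, and the invariant summand of
$Z^{B\bZ_p}$ is~$Z$. Since $Z$ is a module over $L\bS[\omega_{p^\infty}]$, the
chromatic Fourier transform \cite{BCSY24} gives equivalences
$Z^{BG}\simeq Z\wedge BG^\vee_+$ that are natural in the finite abelian
$p$-group $G$, where $G^\vee$ is the Pontryagin dual. Hence the base point
inclusion of $Z$ into the invariant summand of $Z\wedge BC_{p^\infty+}$ is an
equivalence. By Lemma~\ref{sullivan}, $Z\simeq0$.

It follows that $L\bS[\omega_{p^\infty}]$ and its retract $R_\infty$ are
$K(2)$-local. So $R_\infty$ is the $K(2)$-local cyclotomic
$\bZ_p$-extension. By \cite{CSY24} this is $E_2^{h\mathbb{G}^1}$, where
$\mathbb{G}^1$ is the kernel of the reduced determinant
$\mathbb{G}_2\to\bZ_p$. Its $\bZ$-homotopy fixed points are $L_{K(2)}\bS$ by
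\cite{DH04}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Since $L_2$ is smashing, $K(2)$-localization is given on $T(2)$-local spectra
by smashing with $L_{K(2)}\bS\simeq R_\infty^{h\bZ}$. So
Proposition~\ref{unit} says that the cofiber $C$ of $L\bS\to\cT$ is
$K(2)$-local, which is the claim.
\end{proof}

\section{Calculations}\label{sec:calc}

In this section $p\ge7$. Then $V=V(1)$ and $W=V(2)=V/v_2$ are homotopy
associative and commutative ring spectra \cite{Yos77}. We write $E(-)$ for
exterior and $P(-)$ for polynomial algebras over~$\bF_p$, and
$H^*(G_i;\bF_p)=E(u)\otimes P(t)$ for $i\ge1$. In the spectral sequences $u$
and $t$ have total degrees $-1$ and $-2$ and filtrations $1$ and~$2$.
Formulas for differentials hold up to units. Let
$\Lambda=E(\lambda_1,\lambda_2)$, where
$$
|\lambda_1|=2p-1\,,\qquad|\lambda_2|=2p^2-1\,,\qquad|\mu|=2p^2\,,\qquad
|\varepsilon|=2p^2-1\,.
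$$

\subsection{Lifting the generators}

We use the following results of Ausoni and Rognes \cite[\S\S1--5]{AR02}.
One has $V_*\THH(\ell)=\Lambda\otimes P(\mu)$, and $\lambda_1$ and $\lambda_2$
lift to $V_*K(\ell)$. In the homotopy fixed point spectral sequence for the
circle group~$\bT$, the class $v_2$ is detected by $t\mu$, and
\begin{equation}\label{diffs}
d_{2p}(t)=t^{p+1}\lambda_1\,,\qquad d_{2p^2}(t^p)=t^{p^2+p}\lambda_2\,.
\end{equation}
In the spectral sequence for $C_p$ one also has
$d_{2p^2+1}(u)=t^{p^2+1}\mu$. Finally $\varphi(\mu)$ is detected by
$t^{-p^2}$ in the $C_p$-Tate spectral sequence.

\begin{lemma}\label{lift}
Let $k$ be sufficiently large, $\sigma=\psi^{p^k}$ and $X=X(\ell,\sigma)$.

(a) For all $i\ge0$ we have $V_*X_i=\Lambda\otimes P(\mu)$ and
$W_*X_i=\Lambda\otimes P(\mu)\otimes E(\varepsilon)$, with trivial
$G_i$-action. The classes $\lambda_1$ and $\lambda_2$ come from classes in
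$V_*\TR(\ell,\sigma)$.

(b) For all $i\ge1$, in the spectral sequence for $V_*X_i^{hG_i}$ the class
$v_2$ is detected by $t\mu$, the differentials \eqref{diffs} hold, and $u$
survives to the $E_{2p^2+1}$-term.

(c) For all $i\ge0$, the map $\varphi\colon V_*X_i\to V_*X_{i+1}^{tC_p}$ is the
localization that inverts~$\mu$.
\end{lemma}

\begin{proof}
We have $V_*K(\ell)=\colim_sV_*K(j_s)$, and similarly for $\THH$ with
coefficients in $V$ or $W$ and for each $E_r$-term of the homotopy fixed point
spectral sequences. So for some $j=j_s$ we can find
$\lambda_1,\lambda_2\in V_*K(j)$, $\mu\in V_*\THH(j)$ and
$\varepsilon\in W_*\THH(j)$, the last with $v_2$-Bockstein equal to~$1$, such
that the detection of $v_2$ and the three differentials above already hold
for $\THH(j)$. For $k\ge s$ the map of pairs $(j,id)\to(\ell,\sigma)$ induces a
polygonic ring map $\THH(j)\to X$.

(a) Since $V\wedge\ell\simeq H\bF_p$, there are multiplicative identifications
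$V_*\THH(\ell;\ell_{\psi^n})\cong\pi_*\THH(\ell;\bF_p)$ for all~$n$. When
$p^s\mid n$, the resulting map $\THH(j)\to\THH(\ell;\bF_p)$ depends on $n$ only
through a loop in the space of commutative ring maps $j\to H\bF_p$. This loop
is $\gamma^{n/p^s}$, where $\gamma$ is adjoint to
$j\to\ell^{hp^s\bZ}\to H\bF_p^{B\bZ}$. Our classes in $V_*\THH(j)$ are defined
over some compact commutative ring $B\to j$. The group
$\pi_1\Map(B,H\bF_p)$ is a finite $p$-group, since $B$ is a retract of a ring
built from finitely many free cells. So for large $k$ and all $n=p^{k+i}$ the
loop is trivial on~$B$. The classes $\lambda_1$, $\lambda_2$ and $\mu$ then
have the same images as for $n=0$, namely the generators. The description of
$W_*X_i$ follows, since $v_2=0$ in $V_*X_i$. The $G_i$-action is trivial
because the generators come from $\THH(j)$, where it extends to~$\bT$.

(b) The first two claims follow by naturality, restricting from $\bT$ to
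$G_i$. The last holds for $\THH(j)$, and hence for $X_i$, because $u$ is the
transfer of the corresponding class for $C_p\subset G_i$.

(c) The three differentials also hold in the $C_p$-Tate spectral sequence for
$X_{i+1}$. They leave $\Lambda\otimes P(t^{\pm p^2})$, and there is no room
for further differentials. The classes $\varphi(\lambda_1)$ and
$\varphi(\lambda_2)$ are detected by $\lambda_1$ and $\lambda_2$, since these
come from $\TR$. The composite $\THH(j)\to X_{i+1}\to H\bF_p$ is the canonical
equivariant map to $\pi_0/p$, so it does not depend on the twist. Hence
$\varphi(\mu)$ maps to a unit times $t^{-p^2}$ in $\pi_*H\bF_p^{tC_p}$, as it
does for $\THH(\ell)$. Thus $\varphi(\mu)$ is detected by $t^{-p^2}$.
\end{proof}

For the rest of this section $\sigma=\psi^{p^k}$ and $X=X(\ell,\sigma)$, with
$k$ as in the lemma.

\subsection{Spectral sequences}

Let
$$
\Xi=E(u,\lambda_2)\{t^d\lambda_1\mid0<d<p\}\ \oplus\
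E(u,\lambda_1)\{t^{dp}\lambda_2\mid0<d<p\}\,.
$$
This $\Lambda$-module lies in non-negative degrees and is generated in
degrees at most $2p^2-2p-1$.

\begin{lemma}\label{sseq}
For $i\ge1$ the $E_\infty$-terms for $W_*X_i^{tG_i}$ and $W_*X_i^{hG_i}$ are,
respectively,
$$
E(u)\otimes\Lambda\otimes P(t^{\pm p^2})\qquad\text{and}\qquad
\bigl(E(u)\otimes\Lambda\otimes P(t^{p^2},\mu)/(t^{p^2}\mu)\bigr)\oplus\Xi\,.
$$
The $E_\infty$-term for
$W_*X_{i+1}^{tG_{i+1}}\cong W_*(X_{i+1}^{tC_p})^{hG_i}$, filtered as homotopy
fixed points for $G_i$, is $E(u)\otimes\Lambda\otimes P(\mu^{\pm1})$.
\end{lemma}

\begin{proof}
The class $v_2$ vanishes in $W$, so $t\mu$ must be a boundary. This forces
$d_2(\varepsilon)=t\mu$. The other generators come from the spectral sequence
with $V$-coefficients, which has no differentials of length less than~$2p$.
So the homotopy fixed point spectral sequence has
$$
E_3=E_{2p}=E(u)\otimes\Lambda\otimes P(t,\mu)/(t\mu)\,.
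$$
The Tate spectral sequence is obtained by inverting $t$. By
Lemma~\ref{lift}(c) the third spectral sequence is obtained by inverting
$\mu$. It is concentrated in filtrations $0$ and $1$ from $E_3$ on, and
collapses. The identification of its abutment is the Tate orbit lemma
\cite[Lem.~II.4.1]{NS18}.

In the homotopy fixed point spectral sequence, a class of filtration
$r\ge2$ has total degree at most $2p^2+2p-2-r$. Hence $\mu$ supports no
differential of length $r\ge2p$. The two differentials \eqref{diffs} now leave
the stated terms. Here $\Xi$ consists of the classes that are hit in the Tate
spectral sequence by differentials starting in negative filtration. Such
classes come from homotopy orbits, so they are infinite cycles
\cite[\S2]{BM94}. No longer differentials on $u$ or $t^{p^2}$ are possible,
for degree reasons.
\end{proof}

Let $\TR^\oplus$ be the fiber of $\varphi-\can$ in \eqref{TRdef}, with the
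products replaced by sums. Multiplication by the classes of
Lemma~\ref{lift}(a) makes its $W$-homotopy a $\Lambda$-module.

\begin{proposition}\label{modv2}
(a) The groups $W_*\TR(\ell,\sigma)$ are concentrated in degrees between $0$
and $2p^2+2p-2$.

(b) There is a short exact sequence of $\Lambda$-modules
$$
0\to\Sigma^{-2}\Lambda\longto W_*\TR^\oplus\longto\bigoplus_{i\ge1}\Xi_i\to0\,,
$$
where each $\Xi_i$ has a finite filtration with associated graded~$\Xi$.
\end{proposition}

\begin{proof}
Write $H_i=W_*X_i^{hG_i}$ and $\hat H_i=W_*X_i^{tG_i}$. For $i\ge1$ let
$\Xi_i\subset H_i$ consist of the classes of filtration at least~$2$ that are
killed by $\can$, and let $\Xi_0=0$. By Lemma~\ref{sseq} the map $\can$ is
onto the part of non-negative filtration, already on $E_\infty$-terms, and
$\Xi_i$ has associated graded $\Xi$. The map $\varphi$ kills all classes of
filtration at least~$2$, so $\varphi-\can$ factors through the quotients
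$\bar H_i=H_i/\Xi_i$.

For $i\ge1$ both $\bar H_i$ and $\hat H_i$ are free $\Lambda$-modules, with one
generator in each of the degrees $2mp^2$ and $2mp^2-1$, for $m\in\bZ$. The
module $\bar H_0=W_*X_0$ is free on generators in the non-negative degrees
among these. Reduce modulo $(\lambda_1,\lambda_2)$. By Lemma~\ref{sseq} and
Lemma~\ref{lift}(c):
\begin{itemize}
\item $\can\colon\bar H_i\to\hat H_i$ is bijective in degrees $\le0$ and zero in
degrees $>0$;
\item $\varphi\colon\bar H_i\to\hat H_{i+1}$ is bijective in degrees $\ge-1$ and
zero in degrees $<-1$, except that $\bar H_0$ has no generator in degree $-1$.
\end{itemize}
So the reduction of $\varphi-\can$ is bijective outside degrees $0$ and $-1$,
for sums as well as for products. In degree $0$ it has the form
$(x_i)_{i\ge0}\mapsto(x_{i-1}-x_i)_{i\ge1}$. In degree $-1$ it has the same
form, after rescaling, with $x_0=0$.

For products, the first of these maps is surjective with one-dimensional
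kernel and the second is bijective. For sums, the first is bijective and the
second is injective with one-dimensional cokernel. The ideal
$(\lambda_1,\lambda_2)$ is nilpotent. Hence $\varphi-\can$ on
$\prod_i\bar H_i$ is surjective with kernel $\Lambda$, which gives~(a). On
$\bigoplus_i\bar H_i$ it is injective with cokernel $\Sigma^{-1}\Lambda$, which
gives~(b).
\end{proof}

\subsection{The homotopy groups of the fiber}

Let $\TR_\infty=\colim_s\TR_s(\ell,\sigma)$ and
$$
Q=\fib\bigl(\TR(\ell,\sigma)\to\TR_\infty^{h\bZ}\bigr)\,.
$$
This spectrum is $(-2)$-connective. By \eqref{galois}, $LQ$ is the fiber of
$R_k\wedge\cT\to R_\infty^{hp^k\bZ}\wedge\cT$. By Lemma~\ref{Klocal} and
Theorem~\ref{thmA} we get
\begin{equation}\label{LQ}
LQ\simeq R_k\wedge F\wedge\cT\simeq R_k\wedge F\,.
\end{equation}

\begin{theorem}\label{basis}
For $p\ge7$ and $k$ sufficiently large, $V_*Q$ is a free $P(v_2)$-module, and
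there is an isomorphism of $P(v_2^{\pm1})$-modules
$$
\pi_*(V\wedge R_k\wedge F)\cong P(v_2^{\pm1})\otimes
\Bigl(\Sigma^{-2}\Lambda\oplus\bigoplus_{i\ge1}\Xi\Bigr)\,.
$$
\end{theorem}

\begin{proof}
We have $\TR_s(\ell,\sigma)\simeq\TR(\ell,\psi^{p^{k+s}})$. By
Proposition~\ref{modv2}(a) its $W$-homotopy lies in a range of degrees that
does not depend on~$s$. The continuous cohomology of $\bZ_p$ with
coefficients in a discrete $\bF_p$-module agrees with the cohomology of~$\bZ$.
Comparing homotopy fixed point spectral sequences, we find that
$$
\colim_s\,(W\wedge\TR_s(\ell,\sigma))^{hG_s}\longto(W\wedge\TR_\infty)^{h\bZ}
$$
is an equivalence. By \eqref{TRa}, the fiber of
$\TR(\ell,\sigma)\to\TR_s(\ell,\sigma)^{hG_s}$ is the fiber of
$$
\varphi-\can\colon\prod_{i<s}X_i^{hG_i}\longto\prod_{0<i\le s}X_i^{tG_i}\,.
$$
The colimit of these fibers is $\TR^\oplus$. Hence $W_*Q\cong W_*\TR^\oplus$ as
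$\Lambda$-modules.

By Proposition~\ref{modv2}(b) this module is generated in degrees at most
$2p^2-2p-1$. The connecting map $W_nQ\to V_{n-2p^2+1}Q$ vanishes on these
generators, since $V_*Q=0$ below degree $-2$. So they lift to $V_*Q$. The map
$V_*Q\to W_*Q$ is $\Lambda$-linear, hence surjective. Thus $v_2$ acts
injectively on $V_*Q$, with quotient $W_*Q$. As $V_*Q$ is bounded below, it is
free over $P(v_2)$. Now invert $v_2$ and use \eqref{LQ}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
All degrees are taken modulo $|v_2|=2p^2-2$. We use the long exact sequence of
$$
V\wedge R_k\wedge F\longto V\wedge R_k\longto V\wedge R_\infty^{hp^k\bZ}\,.
$$
The first summand of $\Xi$ occupies the degrees $0,1,\dots,2p-2$. The second
occupies the degrees $1-2dp$, $-2dp$, $2p-2dp$ and $2p-2dp-1$, for $0<d<p$.
Since $-2(p-1)p\equiv2p-2$, these together form the set $D$ listed in the
first case of the theorem. The module $\Sigma^{-2}\Lambda$ has one class in
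degree $-2$, and its other three classes lie in degrees in~$D$.

The group $\mathbb{G}_2$ is the product of $\mathbb{G}^1$ and a central copy of
$\bZ_p$, which acts trivially on $\pi_*E_2/(p,v_1)$. By
\cite[Thm.~6.3.22]{Rav86}, and since the descent spectral sequence collapses,
$\pi_*(V\wedge R_\infty^{hp^k\bZ})$ is therefore free over
$P(v_2^{\pm1})\otimes E(\zeta)$ on six classes
$$
1\,,\quad h_0\,,\quad h_1\,,\quad g_0\,,\quad g_1\,,\quad h_0g_1
\qquad\text{of degrees}\qquad
0\,,\quad 2p-3\,,\quad 1-2p\,,\quad 2p-4\,,\quad -2p\,,\quad -3\,.
$$
Here $\zeta$ has degree $-1$ and comes from the generator of
$\pi_{-1}\bS^{B\bZ}$. Of the twelve resulting classes, only $h_0g_1$ and
$\zeta h_0g_1$ have degrees outside $D$, namely $-3$ and $-4$.

Theorem~\ref{basis} and the long exact sequence now give the result in every
degree except $-2$. There the group is the cokernel of the boundary map into
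the one-dimensional space $\pi_{-2}(V\wedge R_k\wedge F)$. The class $\zeta$ is
nonzero in $V_{-1}\TR_\infty^{h\bZ}$, because $\pi_0\TR_\infty$ has an invariant
ring map to~$\bF_p$, given by the residue maps of the local rings
$\pi_0\TR_s(\ell,\sigma)=W(\bZ_p)$ of Witt vectors. Since
$V_{-1}\TR(\ell,\sigma)=0$, the boundary of $\zeta$ is nonzero in $V_{-2}Q$. By
Theorem~\ref{basis} it stays nonzero when $v_2$ is inverted. So the cokernel
is zero.
\end{proof}

\section{Applications}

\subsection{Finite complexes}

At height one the periodic homotopy groups of finite complexes are given by
the work of Mahowald and Miller, and they agree with the $K(1)$-local groups,
see \cite[\S7.5]{Rav92}. At greater heights, Mahowald, Ravenel and Shick
\cite{MRS01} gave conjectural descriptions of the homotopy groups of certain
telescopes, and \cite{BHLS23} showed that the telescopic and $K(n)$-local
groups differ.

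\begin{corollary}\label{cor:finite}
Let $p\ge7$ and let $k$ be sufficiently large. There is a finite complex $Y$ of
type~$2$ with
$$
v_2^{-1}\pi_nY\cong\pi_n(V\wedge R_k)\oplus\pi_{n-1}(V\wedge R_k)
$$
for all $n$, where the right hand side is given by Theorem~\ref{thmB}.
\end{corollary}

\begin{proof}
The Galois extension $R_k$ is dualizable, so $M=V\wedge R_k$ is a compact
$T(2)$-local spectrum. The telescopes of finite complexes of type at least $2$
form a dense stable subcategory of the compact objects. This subcategory
contains $M\vee\Sigma M$, by \cite{Tho97}.
\end{proof}

\subsection{Algebraic $K$-theory of spaces}

Dundas and Rognes \cite[\S4]{DR18} suggest studying the chromatic structure of
$K(\bS)$, and more generally of Waldhausen's $A(X)$, by descent along
$\bS\to MU$, in analogy with the Adams--Novikov spectral sequence. At height
two, $MU$-homology sees only the $K(2)$-localization of a spectrum. Smashing
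the square of Theorem~\ref{thmA} with $A(X)$ describes the rest: for $p\ge5$
there is a Cartesian square
$$
\xymatrix{
L_{T(2)}A(X) \ar[r]\ar[d] & L_{T(2)}(A(X)\wedge\TR(\ell;\ell_\psi)) \ar[d]\\
L_{K(2)}A(X) \ar[r] & L_{K(2)}(A(X)\wedge\TR(\ell;\ell_\psi)) \,.
}
$$
For nonempty $X$ the sphere spectrum is a retract of $A(X)$. Hence the groups of
Theorem~\ref{thmB} are a direct summand of $\pi_*(V\wedge R_k\wedge A(X))$, for
$p\ge7$ and $k$ large. Within that summand, all but finitely many dimensions
in each degree vanish after $K(2)$-localization.

\subsection{The case $k=0$}

Theorem~\ref{thmA} involves no restriction on $k$. It reduces the calculation of
$v_2^{-1}\pi_*V(1)$ itself to that of the spectra $\TR(\ell,\psi^{p^s})$ and the
maps between them. We assumed $k$ large only for Lemma~\ref{lift}. For $k=0$
the classes $\lambda_1$ and $\lambda_2$ need not lift to the twisted $\TR$, and
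the spectral sequences of Lemma~\ref{sseq} may then have further
differentials, which we have not determined.

\begin{thebibliography}{BMCSY25}

\bibitem[AR02]{AR02} C.~Ausoni and J.~Rognes, \emph{Algebraic $K$-theory of
topological $K$-theory}, Acta Math. 188 (2002), 1--39.

\bibitem[BCSY24]{BCSY24} T.~Barthel, S.~Carmeli, T.~M. Schlank and L.~Yanovski,
\emph{The chromatic Fourier transform}, Forum Math. Pi 12 (2024).

\bibitem[BMCSY25]{BMCSY25} S.~Ben-Moshe, S.~Carmeli, T.~M. Schlank and
L.~Yanovski, \emph{Descent and cyclotomic redshift for chromatically localized
algebraic $K$-theory}, J. Amer. Math. Soc. 38 (2025), 521--583.

\bibitem[BM94]{BM94} M.~B\"okstedt and I.~Madsen, \emph{Topological cyclic
homology of the integers}, Ast\'erisque 226 (1994), 57--143.

\bibitem[Bou94]{Bou94} A.~K. Bousfield, \emph{Localization and periodicity in
unstable homotopy theory}, J. Amer. Math. Soc. 7 (1994), 831--873.

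\bibitem[BHLS23]{BHLS23} R.~Burklund, J.~Hahn, I.~Levy and T.~M. Schlank,
\emph{$K$-theoretic counterexamples to Ravenel's telescope conjecture},
arXiv:2310.17459.

\bibitem[CSY22]{CSY22} S.~Carmeli, T.~M. Schlank and L.~Yanovski,
\emph{Ambidexterity in chromatic homotopy theory}, Invent. Math. 228 (2022),
1145--1254.

\bibitem[CSY24]{CSY24} S.~Carmeli, T.~M. Schlank and L.~Yanovski,
\emph{Chromatic cyclotomic extensions}, Geom. Topol. 28 (2024).

\bibitem[CMNN24]{CMNN24} D.~Clausen, A.~Mathew, N.~Naumann and J.~Noel,
\emph{Descent and vanishing in chromatic algebraic $K$-theory via group
actions}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 57 (2024), 1135--1190.

\bibitem[DH04]{DH04} E.~S. Devinatz and M.~J. Hopkins, \emph{Homotopy fixed point
spectra for closed subgroups of the Morava stabilizer groups}, Topology 43
(2004), 1--47.

\bibitem[DM94]{DM94} B.~I. Dundas and R.~McCarthy, \emph{Stable $K$-theory and
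topological Hochschild homology}, Ann. of Math. (2) 140 (1994), 685--701.

\bibitem[DR18]{DR18} B.~I. Dundas and J.~Rognes, \emph{Cubical and cosimplicial
descent}, J. Lond. Math. Soc. (2) 98 (2018).

\bibitem[HRW22]{HRW22} J.~Hahn, A.~Raksit and D.~Wilson, \emph{A motivic
filtration on the topological cyclic homology of commutative ring spectra},
arXiv:2206.11208.

\bibitem[KMN23]{KMN23} A.~Krause, J.~McCandless and T.~Nikolaus, \emph{Polygonic
spectra and TR with coefficients}, arXiv:2302.07686.

\bibitem[Kuh04]{Kuh04} N.~J. Kuhn, \emph{Tate cohomology and periodic localization
of polynomial functors}, Invent. Math. 157 (2004), 345--370.

\bibitem[Kuh06]{Kuh06} N.~J. Kuhn, \emph{Localization of
Andr\'e--Quillen--Goodwillie towers, and the periodic homology of infinite
loopspaces}, Adv. Math. 201 (2006), 318--378.

\bibitem[LMMT24]{LMMT24} M.~Land, A.~Mathew, L.~Meier and G.~Tamme, \emph{Purity
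in chromatically localized algebraic $K$-theory}, J. Amer. Math. Soc. 37 (2024).

\bibitem[Lev22]{Lev22} I.~Levy, \emph{The algebraic $K$-theory of the
$K(1)$-local sphere via TC}, arXiv:2209.05314.

\bibitem[LM12]{LM12} A.~Lindenstrauss and R.~McCarthy, \emph{On the Taylor tower
of relative $K$-theory}, Geom. Topol. 16 (2012), 685--750.

\bibitem[MRS01]{MRS01} M.~Mahowald, D.~C. Ravenel and P.~Shick, \emph{The triple
loop space approach to the telescope conjecture}, Contemp. Math. 271 (2001),
217--284.

\bibitem[NS18]{NS18} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic
homology}, Acta Math. 221 (2018), 203--409.

\bibitem[Rav86]{Rav86} D.~C. Ravenel, \emph{Complex cobordism and stable homotopy
groups of spheres}, Academic Press, 1986.

\bibitem[Rav92]{Rav92} D.~C. Ravenel, \emph{Nilpotence and periodicity in stable
homotopy theory}, Ann. of Math. Stud. 128, Princeton University Press, 1992.

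\bibitem[Sul74]{Sul74} D.~Sullivan, \emph{Genetics of homotopy theory and the
Adams conjecture}, Ann. of Math. (2) 100 (1974), 1--79.

\bibitem[Tho97]{Tho97} R.~W. Thomason, \emph{The classification of triangulated
subcategories}, Compositio Math. 105 (1997), 1--27.

\bibitem[Yos77]{Yos77} Z.~Yosimura, \emph{Ring spectra with coefficients in
$V(1)$ and $V(2)$, II}, Japan. J. Math. (N.S.) 3 (1977).

\end{thebibliography}

\end{document}
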